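\documentclass[12pt]{amsart}
\usepackage[colorlinks=true,citecolor=green,linkcolor=magenta]{hyperref}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\numberwithin{equation}{section}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\ord}{\operatorname{ord}}

\title[Optimal containments of symbolic powers]{Optimal containments of symbolic powers and the containment problem in prime characteristic}
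\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every radical ideal $I$ of big height $h$ in a regular ring satisfies $I^{(hn)} \subseteq I^n$, by work of Ein--Lazarsfeld--Smith, Hochster--Huneke and Ma--Schwede. We show that the exponent $hn$ cannot be lowered for any $h \geqslant 2$ and $n \geqslant 2$, even if $I$ is prime and $I^n$ is replaced by its integral closure. In characteristic $p$ we find the optimal exponent in every case: it is $hn-h+1$, the value proposed by Harbourne, when $n$ is a power of $p$, and it is $hn$ otherwise. More generally, we determine all containments $I^{(m)} \subseteq I^{(a_1)} \cdots I^{(a_n)}$ that hold for every radical ideal of big height $h$ in characteristic $p$. We also show that $hn$ is optimal in mixed characteristic when the residue characteristic is large.
\end{abstract}

\maketitle

\section{Introduction}\label{section intro}

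Let $I$ be a radical ideal in a regular ring $R$. Its {\bf symbolic powers} are the ideals
$$I^{(m)} = \bigcap_{P \in \Min(I)} \left( I^m R_P \cap R \right),$$
and its {\bf big height} is the maximum of the heights of its minimal primes. The containment problem asks how large $m$ has to be for $I^{(m)}$ to lie inside $I^n$. Remarkably, there is a sufficient condition that involves nothing about $I$ except its big height.

\begin{theorem}[Ein--Lazarsfeld--Smith, Hochster--Huneke, Ma--Schwede, Murayama \cite{ELS,HH,MS,Murayama}]\label{ELS}
If $I$ is a radical ideal of big height $h$ in a regular ring, then $I^{(hn)} \subseteq I^n$ for every $n \geqslant 1$.
\end{theorem}

Is this the best one can do? Bocci and Harbourne \cite{BH} showed that the coefficient $h$ of $n$ cannot be decreased. On the other hand, the Pigeonhole Principle used in \cite{HH} gives $I^{(hq-h+1)} \subseteq I^q$ whenever $R$ has characteristic $p$ and $q$ is a power of $p$, which suggests that one might always be able to subtract a constant from $hn$. Huneke asked whether $P^{(3)} \subseteq P^2$ for primes of height $2$, and Harbourne proposed the following.

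\begin{conjecture}[Harbourne, {\cite[Conjecture 8.4.3]{Primer}}]\label{Harbourne}
A radical ideal $I$ of big height $h$ in a regular ring satisfies $I^{(hn-h+1)} \subseteq I^n$ for every $n \geqslant 1$.
\end{conjecture}

This holds when $R/I$ is F-pure \cite{GH}, but not in general: Dumnicki, Szemberg and Tutaj-Gasi\'nska \cite{DST} found points in $\mathbb{P}^2$ with $I^{(3)} \nsubseteq I^2$, and Harbourne and Seceleanu \cite{HS} gave counterexamples in characteristic $p$ for various larger values of $h$ and $n$. In response, Grifo \cite{Grifo} conjectured that each ideal satisfies Harbourne's containment once $n$ is large enough in terms of the ideal, and this was recently proved by Bisui, H\`a and Mahato \cite{BHM}.

These results leave the basic question unanswered. Between Conjecture \ref{Harbourne} and Theorem \ref{ELS} there is a gap of size $h-1$, and a counterexample to the former closes only the first step of that gap. For instance, it does not decide whether all radical ideals of big height $3$ satisfy $I^{(5)} \subseteq I^2$.

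\begin{question}\label{main question}
Given $h$ and $n$, what is the least $m$ such that $I^{(m)} \subseteq I^n$ holds for every radical ideal $I$ of big height $h$ in a regular ring?
\end{question}

We answer this question, and we do so separately in each prime characteristic.

\begin{theoremx}[see Corollary \ref{cor powers}]\label{thmA}
Let $h \geqslant 2$ and $n \geqslant 2$. The least $m$ such that $I^{(m)} \subseteq I^n$ for all radical ideals $I$ of big height $h$ in regular rings of characteristic $p>0$ is
$$m = \left\lbrace \begin{array}{ll} hn-h+1 & \textrm{if } n \textrm{ is a power of } p, \\ hn & \textrm{otherwise.} \end{array} \right.$$
For each smaller $m$ and each field $k$ of characteristic $p$, there is a homogeneous prime $P$ of height $h$ in a polynomial ring over $k$ such that $P^{(m)} \nsubseteq \overline{P^n}$.
\end{theoremx}

Thus the answer to Question \ref{main question} is $hn$, and Theorem \ref{ELS} is optimal for all $h \geqslant 2$ and $n \geqslant 2$. In characteristic $p$, the improvement given by the Pigeonhole Principle is the only one there is. It also follows that no bound depending only on $h$ can tell us when the stable containment of \cite{Grifo,BHM} begins to hold, even if we only want to replace $hn$ by $hn-1$.

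Theorem \ref{thmA} is a special case of a more general classification. Johnson \cite{Johnson} extended Theorem \ref{ELS} by showing that, over a regular ring containing a field,
$$I^{(m)} \subseteq I^{(a_1)} \cdots I^{(a_n)} \quad \textrm{ whenever } \quad m \geqslant \sum_{i=1}^n (a_i+h-1).$$
We determine exactly which containments of this shape are always true in characteristic $p$.

\begin{theoremx}[see Theorem \ref{thm main}]\label{thmB}
Let $h \geqslant 2$. The containment $I^{(m)} \subseteq I^{(a_1)} \cdots I^{(a_n)}$ holds for all radical ideals of big height $h$ in regular rings of characteristic $p$ if and only if
$$\sum_{i=1}^n \,\, \inf_{q = p^e} \, \frac{1}{q} \left\lceil \frac{(a_i+h-1)q-h+1}{m} \right\rceil \leqslant 1.$$
In particular, Johnson's bound is optimal when $n \geqslant 2$ and $p > n(h-1)$.
\end{theoremx}

Our methods also apply in mixed characteristic.

\begin{theoremx}[see Theorem \ref{thm mixed}]\label{thmC}
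Let $h \geqslant 2$ and $n \geqslant 2$, and let $p \geqslant 2(hn-1)^2$ be a prime. There is a prime ideal $P$ of height $h$ in a regular local ring of mixed characteristic $(0,p)$ such that $P^{(hn-1)} \nsubseteq \overline{P^n}$.
\end{theoremx}

Our examples need many variables, and all of them rely on a positive residue characteristic. We do not know the answer to Question \ref{main question} if one restricts to rings containing $\mathbb{Q}$ and $h \geqslant 3$; see Question \ref{question char 0}.

In Section \ref{section positive} we prove the positive half of Theorem \ref{thmB}, which is a variation on known arguments. The new part is the converse. In Section \ref{section primes} we show that it is enough to construct intersections of primary complete intersections with the right properties, since these can be turned into primes. The construction is easiest to see when $p$ is large, and we present that case first, in Section \ref{section first}. The general case is in Section \ref{section general}.

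\section{Containments that hold for every ideal}\label{section positive}

Throughout the paper, $h \geqslant 2$ is an integer, $p$ is a prime, and $q$ and $Q$ denote powers of $p$, including $p^0 = 1$. Given positive integers $m$ and $a$, we set
$$\gamma_q(m,a) = \frac{1}{q} \left\lceil \frac{(a+h-1)q-h+1}{m} \right\rceil \qquad \textrm{and} \qquad \gamma(m,a) = \inf_q \, \gamma_q(m,a).$$
Note that $\gamma_q(m,a)$ converges to $(a+h-1)/m$ as $q$ grows. Therefore $\gamma(m,a) \leqslant (a+h-1)/m$, and if this inequality is strict then the infimum is attained.

In a ring of characteristic $p$, we write $J^{[q]}$ for the ideal generated by the $q$-th powers of the elements of $J$. The Frobenius map of a regular ring is flat \cite{Kunz}, so over a regular ring
\begin{equation}\label{flat}
(J \cap J')^{[q]} = J^{[q]} \cap J'^{[q]} \qquad \textrm{and} \qquad \left( J^{[q]} : f^q \right) = (J : f)^{[q]},
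\end{equation}
and Frobenius powers of $P$-primary ideals are $P$-primary.

The following is the argument of Hochster and Huneke \cite{HH}, with more careful bookkeeping. The pigeonhole step also appears in \cite[Lemma 2.6]{GH}.

\begin{proposition}\label{prop positive}
Let $I$ be a radical ideal of big height $h$ in a regular ring $R$ of characteristic $p$. If $\gamma(m,a_1) + \cdots + \gamma(m,a_n) \leqslant 1$, then
$$I^{(m)} \subseteq I^{(a_1)} \cdots I^{(a_n)}.$$
\end{proposition}

\begin{proof}
Let $f \in I^{(m)}$. We first claim that for all $a$ and $q$,
\begin{equation}\label{pigeonhole}
f^{q \gamma_q(m,a)} \in \left( I^{(a)} \right)^{[q]}.
\end{equation}
This can be checked after localizing at a minimal prime $P$ of $I$. The ideal $PR_P$ has generators $x_1, \ldots, x_h$, and the element in question lies in the ideal generated by the monomials $x_1^{b_1} \cdots x_h^{b_h}$ of degree $(a+h-1)q-h+1$. For such a monomial,
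$$\sum_{i=1}^h \left\lfloor \frac{b_i}{q} \right\rfloor \geqslant \frac{(a+h-1)q-h+1-h(q-1)}{q} > a-1,$$
so it belongs to $(P^a)^{[q]}R_P$. This proves the claim.

Next, for each $a$ and all $q \gg 0$ there is an integer $j \leqslant q\gamma(m,a)+1$ with $f^j \in (I^{(a)})^{[q]}$. If $\gamma(m,a) = (a+h-1)/m$, this is immediate from \eqref{pigeonhole}. Otherwise $\gamma(m,a) = \gamma_{q_0}(m,a)$ for some $q_0$, and we raise the statement \eqref{pigeonhole} for $q_0$ to the power $q/q_0$.

Write $J = I^{(a_1)} \cdots I^{(a_n)}$. Multiplying these memberships for $a = a_1, \ldots, a_n$ gives $f^{q+n} \in J^{[q]}$, and thus $f^n \in (J:f)^{[q]}$, for all $q \gg 0$. If a maximal ideal $\m$ contained $(J:f)$, Krull's Intersection Theorem would give $f = 0$ in the domain $R_\m$, which contradicts $(J:f) \subseteq \m$. Hence $f \in J$.
\end{proof}

Let us work out what the numerical condition says in the main cases of interest.

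\begin{lemma}\label{lemma numerics}
Let $n \geqslant 2$.
\begin{enumerate}[(a)]
\item If $n$ is a power of $p$, then $n\gamma(m,1) \leqslant 1$ if and only if $m \geqslant hn-h+1$.
\item If $n$ is not a power of $p$, then $n\gamma(m,1) \leqslant 1$ if and only if $m \geqslant hn$.
\item If $p > n(h-1)$, then $\sum_{i=1}^n \gamma(m,a_i) \leqslant 1$ if and only if $m \geqslant \sum_{i=1}^n (a_i+h-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\gamma(m,a)$ is nonincreasing in $m$. The stated bounds are sufficient because $\gamma_n(hn-h+1,1) = 1/n$ in case (a), and because $\gamma(m,a) \leqslant (a+h-1)/m$ in the other two cases. It remains to see that the inequality fails when $m$ is one less than the stated bound.

In (a) and (b) we then have $h/m > 1/n$, so it is enough to show that $\gamma_q(m,1) > 1/n$ for every $q$. Suppose instead that the positive integer $j = q\gamma_q(m,1)$ satisfies $jn \leqslant q$. In case (a),
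$$jm = j(hn-h) \leqslant hq-h.$$
In case (b), $n$ does not divide $q$, so $jn \leqslant q-1$ and
$$jm = j(hn-1) < hq-h.$$
Both contradict the inequality $jm \geqslant hq-h+1$, which holds by the definition of $j$.

In (c), take $m = \sum_i (a_i+h-1) - 1$. Since $n \geqslant 2$, we have $a_i+h-1 \leqslant m$, and so $\gamma_1(m,a_i) = 1 \geqslant (a_i+h-1)/m$. For $q \geqslant p$,
$$\gamma_q(m,a_i) \geqslant \frac{a_i+h-1}{m} - \frac{h-1}{mp}.$$
Therefore
$$\sum_{i=1}^n \gamma(m,a_i) \geqslant \frac{m+1}{m} - \frac{n(h-1)}{mp} > 1. \qedhere$$
\end{proof}

\section{From complete intersections to prime ideals}\label{section primes}

We will detect the failure of a containment by restricting to a curve. Suppose that $\sigma \colon R \to V$ is a ring homomorphism, where $V$ is either $k[t]$ or a discrete valuation ring with uniformizer $t$. If $\sigma(J) \subseteq (t^e)$ and $\sigma(F) \notin (t^e)$, then $F$ is not in the integral closure $\overline{J}$ of $J$.

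The ideals we know how to construct are far from being radical. The following lemma, which is in the spirit of generic linkage \cite{HU}, deforms them to primes of the same height.

\begin{lemma}\label{lemma prime}
Let $R$ be a regular domain and $P_1, \ldots, P_\ell$ be distinct primes of height $h$. For each $r$, let $\q_r$ be an ideal generated by $h$ elements whose radical is $P_r$, and let $F \in \q_1^m \cap \cdots \cap \q_\ell^m$. Write $\rho \colon R[u_1, \ldots, u_h] \to R$ for the map that sets the variables $u_i$ equal to $0$. Then there exist a prime $P$ of height $h$ in $R[u_1, \ldots, u_h]$ and an element $\widetilde{F} \in P^{(m)}$ such that $\rho(\widetilde{F}) = F$ and
$$\rho\left( P^{(a)} \right) \subseteq \q_1^a \cap \cdots \cap \q_\ell^a \quad \textrm{ for all } a \geqslant 1.$$
\end{lemma}

\begin{proof}
Each $\q_r$ is a complete intersection in a Cohen--Macaulay ring, so all of its powers are $P_r$-primary. Let $f_{r,1}, \ldots, f_{r,h}$ generate $\q_r$, choose $e_r \in \prod_{s \neq r} \q_s^2$ outside of $P_r$, and set
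$$g_i = e_1 f_{1,i} + \cdots + e_\ell f_{\ell,i}.$$
Then $g_i \equiv e_r f_{r,i}$ modulo $\q_r^2$. Thus $g_1, \ldots, g_h$ lie in every $\q_r$, and they generate $\q_r R_{P_r}$ by Nakayama's Lemma. It follows that $\left( (g_1, \ldots, g_h)^m : F \right)$ is not contained in any $P_r$. By prime avoidance, there exist $\psi \notin P_1 \cup \cdots \cup P_\ell$ and a form $\Psi$ of degree $m$ with coefficients in $R$ such that
$$\psi F = \Psi(g_1, \ldots, g_h).$$

Let $P$ be the kernel of the $R$-algebra map $R[u_1, \ldots, u_h] \to R_\psi$ given by $u_i \mapsto -g_i/\psi$. This is a prime that does not contain $\psi$. After inverting $\psi$, it is generated by the elements $u_i + g_i/\psi$, which can be taken as the variables of $R_\psi[u_1, \ldots, u_h]$. Hence $P$ has height $h$, and
$$P^{(a)} = \left( (g_1 + \psi u_1, \ldots, g_h + \psi u_h)^a : \psi^\infty \right).$$
The polynomial $\Psi(g_1 + \psi u_1, \ldots, g_h + \psi u_h)$ has constant term $\psi F$, and its other coefficients are also multiples of $\psi$. Dividing it by $\psi$, we obtain $\widetilde{F} \in P^{(m)}$ with $\rho(\widetilde{F}) = F$.

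Finally, if $f \in P^{(a)}$, then $\psi^e \rho(f) \in (g_1, \ldots, g_h)^a \subseteq \q_r^a$ for some $e$. Since $\q_r^a$ is $P_r$-primary and $\psi \notin P_r$, we conclude that $\rho(f) \in \q_r^a$.
\end{proof}

\begin{remark}\label{remark homogeneous}
Over a field, we can also make the prime homogeneous. Given a prime $P$ in $k[x_1, \ldots, x_N]$, let $P^*$ be its homogenization in $k[x_0, \ldots, x_N]$. Inverting $x_0$ gives the ring $k[x_1/x_0, \ldots, x_N/x_0][x_0^{\pm 1}]$, in which $P^*$ is extended from a copy of $P$. Thus $P^*$ is a prime of the same height as $P$, the homogenization of an element of $P^{(m)}$ lies in $(P^*)^{(m)}$, and setting $x_0 = 1$ sends $(P^*)^{(a)}$ into $P^{(a)}$.
\end{remark}

\section{A first family of examples}\label{section first}

For a single complete intersection $\q$, the fact that an element is not in $\q$ may be impossible to detect with a valuation. The point of the next result is that it becomes visible to a valuation once we intersect enough independent copies of $\q$. This part of the argument works in any characteristic.

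\begin{proposition}\label{prop copies}
Let $V$ be a discrete valuation ring with uniformizer $t$, and let $\q$ be an ideal in $V[y_2, \ldots, y_h]$ which is generated by $h$ elements and has radical $\n = (t, y_2, \ldots, y_h)$. Suppose that
$$t^N \in \q^m \qquad \textrm{and} \qquad t^{\ell-1} \notin \q.$$
Then there is a prime $P$ of height $h$ in a polynomial ring over $V$ such that $P^{(m)} \nsubseteq \overline{P^n}$ for all $n > N/\ell$. The same holds after localizing at the maximal ideal generated by $t$ and the variables.
\end{proposition}

\begin{proof}
Let $R$ be the polynomial ring over $V$ in $\ell$ blocks of variables $y_{r,2}, \ldots, y_{r,h}$, where $1 \leqslant r \leqslant \ell$. Let $\q_r$ and $P_r$ be the ideals of $R$ obtained by writing $\q$ and $\n$ in the $r$-th block. Then $\q_r$ is $P_r$-primary, $t^N \in \q_r^m$, and $t^{\ell-1} \notin \q_r$.

Given $g \in \q_1 \cap \cdots \cap \q_\ell$, let $g_r$ be the result of setting the first $r$ blocks equal to $0$. We claim that $t^r$ divides $g_r$ for $0 \leqslant r \leqslant \ell$. This is clear for $r = 0$, so suppose that $g_{r-1} = t^{r-1} b$. The generators of $\q_r$ only involve the $r$-th block, so $g_{r-1}$ is still in $\q_r$. Since $t^{r-1} \notin \q_r$, we must have $b \in P_r$. Setting the $r$-th block equal to $0$ now turns $b$ into a multiple of $t$, and the claim follows.

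Apply Lemma \ref{lemma prime} with $F = t^N$, and let $\sigma$ be the map to $V$ that sets all the variables, including the $u_i$, equal to $0$. By the claim, $\sigma(P) \subseteq (t^\ell)$, so $\sigma(P^n) \subseteq (t^{n\ell})$. On the other hand, $\widetilde{F} \in P^{(m)}$ and $\sigma(\widetilde{F}) = t^N$. Therefore $\widetilde{F} \notin \overline{P^n}$ when $n\ell > N$. The last statement holds because $\sigma$ factors through the localization.
\end{proof}

To use Proposition \ref{prop copies}, we need an element that stays out of $\q$ for a long time, but then falls into $\q^m$ unexpectedly fast. This is what happens to a sum of parameters in residue characteristic $p$.

\begin{theorem}\label{thm mixed}
Let $n \geqslant 2$, let $m = hn-1$, and let $p \geqslant 2m^2$ be a prime. There is a prime $P$ of height $h$ in a regular local ring of mixed characteristic $(0,p)$ such that $P^{(m)} \nsubseteq \overline{P^n}$.
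\end{theorem}

\begin{proof}
Take $V = \mathbb{Z}_{(p)}[t]/(t^p - p)$. Set $d = \lfloor p/m \rfloor$, so that $d \geqslant 2m$, and consider
$$y_1 = t - y_2 - \cdots - y_h \qquad \textrm{and} \qquad \q = \left( y_1^d, \ldots, y_h^d \right) \subseteq V[y_2, \ldots, y_h].$$
The radical of $\q$ is $\n$. Expanding $t^p = (y_1 + \cdots + y_h)^p$, we get $t^p = y_1^p + \cdots + y_h^p + p\theta$ for some $\theta \in \n$. Since $p = t^p$ and $p \geqslant md$,
$$(1-\theta)\, t^p = y_1^p + \cdots + y_h^p \in \q^m.$$
The ideal $\q^m$ is $\n$-primary, so $t^p \in \q^m$. In particular $p \in \q$, and
$$V[y_2, \ldots, y_h]/\q \cong \mathbb{F}_p[y_1, \ldots, y_h]/(y_1^d, \ldots, y_h^d).$$
In this quotient,
$$t^{h(d-1)} = \frac{(h(d-1))!}{((d-1)!)^h} \, (y_1 \cdots y_h)^{d-1},$$
which is nonzero because $h(d-1) < md \leqslant p$. So Proposition \ref{prop copies} applies with $N = p$ and $\ell = h(d-1)+1$. Finally,
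$$n\ell = (m+1)(d-1)+n = md + (d-m) + (n-1) > md+m > p. \qedhere$$
\end{proof}

\begin{example}
The same computation works over $V = k[t]_{(t)}$, where $k$ has characteristic $p$. Take $h = 3$, $m = 5$ and $p = 53$, and let
$$\q = \left( y^{10},\, z^{10},\, (t-y-z)^{10} \right).$$
Then $t^{53} \in \q^5$, while $t^{27} \notin \q$. Since $2 \cdot 28 > 53$, intersecting $28$ copies of $\q$ leads to a prime of height $3$ with $P^{(5)} \nsubseteq \overline{P^2}$.
\end{example}

\section{The containment problem in characteristic $p$}\label{section general}

To reach every prime $p$ and the exact constants $\gamma(m,a)$, we will replace the sum of powers in Section \ref{section first} by a generic form of degree $m$. The reason is that $\gamma(m,a)$ is an F-threshold, in the sense of \cite{MTW}, of such a form. For $a = 1$, the next lemma is contained in the computations of Hern\'andez, Teixeira and Witt \cite{HTW} and of Smith and Vraciu \cite{SV}; we give a direct proof for all $a$.

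\begin{lemma}\label{lemma generic}
Let $K$ be a field of characteristic $p$, and let
$$\Phi = \sum_{|\alpha| = m} c_\alpha X^\alpha \in K[X_1, \ldots, X_h],$$
where the $c_\alpha \in K$ are algebraically independent over $\mathbb{F}_p$. If $1 \leqslant a \leqslant m$ and $0 \leqslant j < Q\gamma(m,a)$, then
$$\Phi^j \notin \left( X_1^{aQ}, X_2^Q, \ldots, X_h^Q \right).$$
\end{lemma}

\begin{proof}
Write $Q = p^e$. Since $\gamma(m,a) \leqslant \gamma_1(m,a) = 1$, we have $j < Q$, so the base $p$ expansion of $j$ has the form $j = j_0 + j_1 p + \cdots + j_{e-1}p^{e-1}$. Then
$$\Phi^j = \prod_{i=0}^{e-1} \left( \Phi^{j_i} \right)^{p^i}.$$
As $j_i < p$, no multinomial coefficient in the expansion of $\Phi^{j_i}$ vanishes, so every monomial of degree $mj_i$ in $X$ appears in $\Phi^{j_i}$. Moreover, by uniqueness of base $p$ expansions, different choices of one term from each of these expansions give different monomials in the $c_\alpha$, so there is no cancellation in the product. Therefore $X^U$ appears in $\Phi^j$ whenever
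$$U = \sum_{i=0}^{e-1} p^i v_i \quad \textrm{ with } v_i \in \mathbb{N}^h \textrm{ and } |v_i| = mj_i.$$

For $0 \leqslant i \leqslant e$, set $B_i = (ap^{e-i}-1, \, p^{e-i}-1, \ldots, p^{e-i}-1) \in \mathbb{N}^h$. We want such a $U$ with $U \leqslant B_0$ in each coordinate. We choose $v_{e-1}, \ldots, v_0$ in this order, in such a way that the vectors defined by $U_e = 0$ and $U_i = pU_{i+1} + v_i$ satisfy $U_i \leqslant B_i$. If $U_{i+1} \leqslant B_{i+1}$, then $pU_{i+1} \leqslant B_i$, so a suitable $v_i$ exists as long as $p|U_{i+1}| + mj_i \leqslant |B_i|$. Writing $q = p^{e-i}$, this condition reads
\begin{equation}\label{capacity}
m \left\lfloor j/p^i \right\rfloor \leqslant (a+h-1)q-h.
\end{equation}
And indeed,
$$\left\lfloor j/p^i \right\rfloor < q\gamma(m,a) \leqslant \left\lceil \frac{(a+h-1)q-h+1}{m} \right\rceil,$$
which is equivalent to \eqref{capacity} once we drop the middle term. We can now take $U = U_0$.
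\end{proof}

\begin{discussion}\label{discussion tower}
In Proposition \ref{prop copies}, each copy of $\q$ forced one more factor of $t$. We will imitate this with a tower of polynomial rings $R_0 \subseteq \cdots \subseteq R_\ell$, where the role of $t$ in $R_r$ is played by a polynomial $G_r$. This polynomial will look like a generic form of degree $m$ along a prime $P_r$ of height $h$, and it will restrict to a power of $G_{r-1}$ on $R_{r-1}$.

Fix a field $k$ of characteristic $p$, an integer $m \geqslant 1$, and $Q > m$, and set $\ell = Q^2$. We start with $R_0 = k[t]$ and $G_0 = t$. For $1 \leqslant r \leqslant \ell$, let $R_r$ be obtained from $R_{r-1}$ by adjoining variables $y_{r,2}, \ldots, y_{r,h}$ and one variable $c_{r,\alpha}$ for each $\alpha \in \mathbb{N}^h$ with $|\alpha| = m$. Write $y_{r,1} = G_{r-1}$, and define
$$P_r = (y_{r,1}, \ldots, y_{r,h}), \qquad w_r = \prod_{i < r} y_{i,2}^{\,mQ^r},$$
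and
$$G_r = G_{r-1}^Q + w_r \sum_{|\alpha| = m} c_{r,\alpha} \, y_{r,1}^{\alpha_1} \cdots y_{r,h}^{\alpha_h}.$$
Let $\rho_r \colon R_r \to R_{r-1}$ be the map that sets the new variables equal to $0$. Then
\begin{equation}\label{restriction}
\rho_r(G_r) = G_{r-1}^Q \qquad \textrm{and} \qquad \rho_r(P_r) = (G_{r-1}).
\end{equation}
In particular, the composition $\sigma = \rho_1 \circ \cdots \circ \rho_\ell \colon R_\ell \to k[t]$ sends $G_r$ to $t^{Q^r}$. We will use the same symbol for an ideal of $R_r$ and for its extension to the later rings in the tower.
\end{discussion}

\begin{lemma}\label{lemma tower}
With the notation of Discussion \ref{discussion tower}, the following hold for $1 \leqslant r \leqslant \ell$.
\begin{enumerate}[(a)]
\item The polynomial $G_r$ is irreducible, and $P_1, \ldots, P_r$ are distinct primes of height $h$.
\item For all $1 \leqslant i \leqslant r$, we have $G_r \in \left( P_i^{[Q^{r-i}]} \right)^m$.
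\item If $1 \leqslant a \leqslant m$ and $0 \leqslant j < Q\gamma(m,a)$, then $\left( (P_r^a)^{[Q]} : G_r^j \right) \subseteq P_r$ in $R_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By induction, $G_{r-1}$ is irreducible, so $P_r$ is a prime of height $h$. It differs from the earlier $P_i$, since they do not contain $y_{r,2}$. Now $G_r$ has degree $1$ as a polynomial in the $c_{r,\alpha}$, and two of its coefficients are $G_{r-1}^Q$ and $w_r y_{r,2}^m$. The second one is a product of variables that $\sigma$ sends to $0$, while $\sigma(G_{r-1}) \neq 0$. So these two coefficients are coprime, and $G_r$ is irreducible.

(b) For $i = r$ this holds because $Q > m$. For $i < r$, by induction we have
$$G_{r-1}^Q \in \left( \left( P_i^{[Q^{r-1-i}]} \right)^m \right)^{[Q]} = \left( P_i^{[Q^{r-i}]} \right)^m,$$
and $w_r$ is in the same ideal, as it is a multiple of $y_{i,2}^{\,mQ^{r-i}}$.

(c) The elements $y_{r,1}, \ldots, y_{r,h}$ form a regular system of parameters of $(R_r)_{P_r}$. The residue field $K$ of this ring is obtained from the fraction field of $R_{r-1}/(G_{r-1})$ by adjoining the variables $c_{r,\alpha}$, and $w_r$ is nonzero in $K$ by the proof of (a). Since $Q > m$, the initial form of $G_r$ in the associated graded ring $K[X_1, \ldots, X_h]$ is $w_r \Phi$, with $\Phi$ as in Lemma \ref{lemma generic}.

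If (c) failed, then in $(R_r)_{P_r}$ we would have
$$G_r^j \in (P_r^a)^{[Q]} \subseteq \left( y_{r,1}^{aQ}, y_{r,2}^Q, \ldots, y_{r,h}^Q \right).$$
The initial ideal of an ideal generated by monomials in a regular system of parameters is generated by the same monomials. Thus we would get $\Phi^j \in (X_1^{aQ}, X_2^Q, \ldots, X_h^Q)$, contradicting Lemma \ref{lemma generic}.
\end{proof}

We can now show that the numbers $\gamma(m,a)$ are realized by prime ideals, up to an arbitrarily small error. We write $\ord$ for the $t$-adic order on $k[t]$.

\begin{theorem}\label{thm construction}
Let $k$ be a field of characteristic $p$, and let $Q > m \geqslant 1$. There exist a homogeneous prime $P$ of height $h$ in a polynomial ring $S$ over $k$, an element $F \in P^{(m)}$, and a $k$-algebra map $\tau \colon S \to k[t]$ such that $\tau(F) = t^D$ for some $D \geqslant 1$, and
$$\ord \tau(f) \geqslant \left( \gamma(m,a) - \frac{1}{Q} \right) D \qquad \textrm{for all } 1 \leqslant a \leqslant m \textrm{ and all } f \in P^{(a)}.$$
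\end{theorem}

\begin{proof}
We use the tower in Discussion \ref{discussion tower}, and set $D = Q^\ell$. For $1 \leqslant r \leqslant \ell$, consider the ideal
$$\q_r = P_r^{[Q^{\ell-r}]} \subseteq R_\ell,$$
which is generated by $h$ elements and has radical $P_r$. By Lemma \ref{lemma tower}, $G_\ell \in \q_r^m$ for all $r$, and we know that $\sigma(G_\ell) = t^D$. We will prove that
\begin{equation}\label{goal}
\ord \sigma(g) \geqslant \left( \gamma(m,a) - \frac{1}{Q} \right) D \qquad \textrm{for all } 1 \leqslant a \leqslant m \textrm{ and all } g \in \q_1^a \cap \cdots \cap \q_\ell^a.
\end{equation}
The theorem then follows by applying Lemma \ref{lemma prime} to $G_\ell$, homogenizing as in Remark \ref{remark homogeneous}, and letting $\tau$ set $x_0 = 1$ and $u_1 = \cdots = u_h = 0$ before applying $\sigma$.

Fix $a$ and $g$ as in \eqref{goal}, and let $j$ be the largest integer with $j < Q\gamma(m,a)$. Thus $0 \leqslant j < Q$ and $j/Q \geqslant \gamma(m,a) - 1/Q$. Set $g_\ell = g^Q$ and $g_{r-1} = \rho_r(g_r)$, so that $g_r \in R_r$. Since $\q_r$ is generated by elements of $R_r$, which are fixed by the later maps in the tower,
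\begin{equation}\label{membership}
g_r \in (\q_r^a)^{[Q]} = (P_r^a)^{[Q^{\ell-r+1}]} \quad \textrm{ in } R_r, \quad \textrm{ for } 1 \leqslant r \leqslant \ell.
\end{equation}
We claim that for $0 \leqslant s \leqslant \ell$,
$$g_{\ell-s} \textrm{ is divisible by } G_{\ell-s}^{\,e_s}, \qquad \textrm{where } e_s = \min \lbrace s, jQ \rbrace \, Q^{s-1}.$$
There is nothing to prove for $s = 0$. Suppose that the claim holds for some $s < \ell$, set $r = \ell-s$, and write $g_r = b \, G_r^{e_s}$. By \eqref{restriction},
$$g_{r-1} = \rho_r(b) \, G_{r-1}^{\,Qe_s}.$$
If $s \geqslant jQ$, then $e_{s+1} = Qe_s$ and we are done. If $s < jQ$, then $e_s \leqslant jQ^s$, so by \eqref{membership} we have
$$b \left( G_r^j \right)^{Q^s} \in \left( (P_r^a)^{[Q]} \right)^{[Q^s]}.$$
By \eqref{flat} and Lemma \ref{lemma tower} (c),
$$b \in \left( (P_r^a)^{[Q]} : G_r^j \right)^{[Q^s]} \subseteq P_r^{[Q^s]}.$$
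Using \eqref{restriction} once more, $\rho_r(b)$ is divisible by $G_{r-1}^{Q^s}$. Since in this case $Qe_s + Q^s = (s+1)Q^s = e_{s+1}$, the claim follows.

Finally, $\ell = Q^2 > jQ$, so $e_\ell = jQ^\ell = jD$. The claim for $s = \ell$ says that $g_0 = \sigma(g)^Q$ is divisible by $t^{jD}$. Therefore $\ord \sigma(g) \geqslant (j/Q)D$, which gives \eqref{goal}.
\end{proof}

\begin{theorem}\label{thm main}
Let $k$ be a field of characteristic $p$, and let $m, a_1, \ldots, a_n$ be positive integers. The following are equivalent:
\begin{enumerate}[(a)]
\item $I^{(m)} \subseteq I^{(a_1)} \cdots I^{(a_n)}$ for every radical ideal $I$ of big height $h$ in a regular ring of characteristic $p$;
\item $P^{(m)} \subseteq \overline{P^{(a_1)} \cdots P^{(a_n)}}$ for every homogeneous prime $P$ of height $h$ in a polynomial ring over $k$;
\item $\gamma(m,a_1) + \cdots + \gamma(m,a_n) \leqslant 1$.
\end{enumerate}
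\end{theorem}

\begin{proof}
Proposition \ref{prop positive} says that (c) implies (a), and (b) is a consequence of (a). Suppose that (c) fails. If $a_i > m$ for some $i$, then (b) fails for a prime generated by $h$ variables, so we may assume that $a_i \leqslant m$ for all $i$. Choose $Q > m$ so large that
$$\sum_{i=1}^n \left( \gamma(m,a_i) - \frac{1}{Q} \right) > 1,$$
and take $P$, $F$, $\tau$ and $D$ as in Theorem \ref{thm construction}. Then $\tau$ maps $P^{(a_1)} \cdots P^{(a_n)}$ into $(t^{D+1})$, while $\tau(F) = t^D$. So $F$ is an element of $P^{(m)}$ which is not in the integral closure of this product, and (b) fails.
\end{proof}

Combining Theorem \ref{thm main} with Lemma \ref{lemma numerics}, we obtain the remaining statements in the introduction.

\begin{corollary}\label{cor powers}
Let $n \geqslant 2$, and consider all radical ideals $I$ of big height $h$ in regular rings of characteristic $p$.
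\begin{enumerate}[(a)]
\item If $n$ is a power of $p$, then $I^{(m)} \subseteq I^n$ for all $I$ if and only if $m \geqslant hn-h+1$.
\item If $n$ is not a power of $p$, then $I^{(m)} \subseteq I^n$ for all $I$ if and only if $m \geqslant hn$.
\item If $p > n(h-1)$, then $I^{(m)} \subseteq I^{(a_1)} \cdots I^{(a_n)}$ for all $I$ if and only if $m \geqslant \sum_i (a_i+h-1)$.
\end{enumerate}
For smaller $m$, the containment fails, even up to integral closure, for a homogeneous prime of height $h$ in a polynomial ring over any given field of characteristic $p$.
\end{corollary}

\begin{remark}
Since the primes in Corollary \ref{cor powers} are homogeneous, the containments still fail after we localize and complete at the homogeneous maximal ideal, and the ideals stay prime. So the same conclusions hold for primes in power series rings $k[\![x_0, \ldots, x_N]\!]$. Taking $h = n = 2$, we see that Huneke's question has a positive answer for all regular local rings of characteristic $p$ exactly when $p = 2$.
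\end{remark}

We end with the case that our examples do not reach.

\begin{question}\label{question char 0}
Let $h \geqslant 3$ and $n \geqslant 2$. Is there a radical ideal $I$ of big height $h$ in a regular ring containing $\mathbb{Q}$ such that $I^{(hn-1)} \nsubseteq I^n$?
\end{question}

By Proposition \ref{prop copies}, to give a positive answer it would be enough to find an integer $\ell$ and a complete intersection $\q \subseteq \mathbb{C}[t, y_2, \ldots, y_h]$, primary to the ideal of the origin, such that $t^{\ell-1} \notin \q$ but $t^{n\ell-1} \in \q^{hn-1}$.

\end{document}
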